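\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Var}{\operatorname{Var}_{\mathrm{MRC}}}

\title{Sections of smooth proper families over special varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Seidel and McDuff showed by symplectic methods that a smooth projective family over $\PP^1$ has a section. We extend this to smooth proper families of algebraic spaces over any base which is special in the sense of Campana: after one finite \'etale cover of the base, every curve in the base lifts, and its lifts are Zariski dense. In particular, a smooth proper family over an elliptic curve has a section after an isogeny, and a fibration over $\PP^1$ with at most two singular fibers has a rational multisection through a general point. The latter removes the hypothesis on the first Chern class from a theorem of Pieloch. The main step is that the maximal rationally connected quotient of the family becomes birational to a product on a finite \'etale cover.
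\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of sections of proper morphisms over the complex numbers. Recall that a smooth projective variety is \emph{rationally connected} if two general points lie on a rational curve. By the theorem of Graber, Harris and Starr \cite{GHS}, a fibration over a curve with rationally connected general fiber has a section.

Symplectic geometry provides a second source of sections, in which the fiber is arbitrary but the family is assumed not to degenerate. The invertibility of the Seidel element implies that a smooth projective morphism onto $\PP^1$ has a section \cite{Sei,McD}. Pieloch \cite{Pie} proved the same when there is one singular fiber. When there are two, he found multisections of genus zero, provided that the first Chern class of the total space is supported in a single fiber. These results leave the following questions.

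\begin{ques}\label{q:curves}
Does every smooth projective family over $\GG_m$, or over an elliptic curve, have a section after a finite \'etale base change?
\end{ques}

\begin{ques}\label{q:proper}
Do the theorems of Seidel--McDuff and Pieloch have proofs within algebraic geometry? Do they hold for proper families, which need not carry a K\"ahler form?
\end{ques}

\begin{ques}\label{q:higher}
Over which varieties of higher dimension does every smooth proper family have sections along all curves, after a fixed finite \'etale cover?
\end{ques}

We answer the first two questions affirmatively, and show that all special varieties have the property in the third.

We first fix the terminology. A \emph{smooth proper family} is a smooth proper morphism $f\colon X\to B$ with geometrically connected fibers, from an algebraic space to a smooth connected quasi-projective complex variety. Let $\bar B$ be a smooth projective compactification of $B$ with simple normal crossing (snc) boundary $D$. The variety $B$ is \emph{special} \cite{Cam11} if, for every $d>0$, no invertible subsheaf of $\Omega^d_{\bar B}(\log D)$ has Iitaka dimension $d$. The special curves are $\PP^1$, $\AAA^1$, $\GG_m$ and the elliptic curves. Rationally connected projective manifolds and varieties of logarithmic Kodaira dimension zero are special.

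Every variety has a maximal rationally connected (MRC) quotient, that is, a dominant rational map with rationally connected general fiber onto a variety which is not uniruled. In view of \cite{GHS}, the questions above are really about these quotients.

\begin{defn}
Let $f\colon X\to B$ be a smooth proper family, and let $Z$ be the MRC quotient of its geometric generic fiber. We write $\Var(f)$ for the least transcendence degree over $\CC$ of an algebraically closed field between $\CC$ and $\overline{\CC(B)}$ over which some birational model of $Z$ is defined.
\end{defn}

If $\Var(f)=0$, the family of quotients is birationally trivial on some ramified cover of $B$. Our first result says that the ramification can be avoided.

\begin{thm}\label{thm:etale}
Let $f\colon X\to B$ be a smooth proper family with $\Var(f)=0$. There are a connected finite \'etale cover $B'\to B$ and a smooth projective complex variety $F$ such that, for every scheme-theoretic point $p\in B'$, the fiber $X_p$ has an MRC quotient $X_p\dashrightarrow F_{k(p)}$ defined over $k(p)$.
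\end{thm}

The second result extends the hyperbolicity conjectures of Viehweg and Campana to families with arbitrary, possibly uniruled, fibers.

\begin{thm}\label{thm:variation}
Let $f\colon X\to B$ be a smooth proper family with $\Var(f)>0$. For some $d\geq\Var(f)$, the sheaf $\Omega^d_{\bar B}(\log D)$ contains an invertible sheaf of Iitaka dimension $d$. In particular $B$ is not special, and it is of log general type if $\Var(f)=\dim B$.
\end{thm}

Together they give the main theorem.

\begin{thm}\label{thm:main}
Let $f\colon X\to B$ be a smooth proper family over a special variety. There is a connected finite \'etale cover $B'\to B$ such that, for every smooth connected curve $C$ and every morphism $C\to B'$, the sections of $X\times_BC\to C$ are Zariski dense in $X\times_BC$.
\end{thm}

For example, a smooth proper family over a K3 surface, or over a simply connected projective Calabi--Yau manifold, has a section along every curve in the base. For bases of dimension one we obtain the following.

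\begin{cor}\label{cor:curves}
Let $X$ be a smooth proper algebraic space, and let $f\colon X\to C$ be a surjective morphism with connected fibers onto a smooth projective curve.
\begin{enumerate}
\item If $C=\PP^1$ and $f$ has at most one singular fiber, then a section passes through a general point of $X$.
\item If $C=\PP^1$ and $f$ is smooth over $\GG_m$, then for some $m>0$ a general point of $X$ is in the image of a morphism $u\colon\PP^1\to X$ with $f(u(t))=t^m$.
\item If $C$ is elliptic and $f$ is smooth, then there is an isogeny $C'\to C$ such that a general point of $X$ is in the image of a $C$-morphism $C'\to X$.
\end{enumerate}
\end{cor}

\begin{rem}
The following examples show the limits of Theorem \ref{thm:main}.
\begin{enumerate}
\item The cover is needed. Let $G=\mathbb Z/2$ act by a translation on an elliptic curve $E$ and freely on a curve $T$ of genus $3$. Then $(E\times T)/G\to E/G$ has no section.
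\item There need not be a rational section over $B'$. Take a Severi--Brauer scheme with non-zero Brauer class over a K3 surface.
\item The statement is false for general complex manifolds. An elliptic Hopf surface, smooth over $\PP^1$, contains no rational curve.
\item Some hypothesis on $B$ is needed. By the Mordell conjecture over function fields, a Kodaira fibration has finitely many sections over each finite cover of its base.
\end{enumerate}
\end{rem}

\begin{rem}
We describe the relation to earlier work.
\begin{enumerate}
\item For projective families whose fibers have good minimal models, results of the type of Theorem \ref{thm:variation} are due to Viehweg--Zuo \cite{VZ01,VZ02}, Campana--P\u aun \cite{CP}, Popa--Schnell \cite{PS} and Taji \cite{Taj16,Taj23}. We use the cyclic covers and Higgs sheaves of Viehweg and Zuo, and the passage to an orbifold base from Jabbusch--Kebekus \cite{JK} and \cite{Taj16}.
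\item Church \cite{Chu} proved that a smooth projective family over an abelian variety, whose fibers have good minimal models, is birational to a product after an isogeny. He also studied MRC quotients of varieties with nowhere vanishing $1$-forms. The idea of replacing the canonical bundle by a subsheaf of $\Omega^k$ coming from the MRC quotient appears there.
\item Theorem \ref{thm:variation}, and hence Theorem \ref{thm:main} and Corollary \ref{cor:curves}, use the recent proof of abundance and non-vanishing \cite{OAI}. It is applied once, to give a good minimal model of the MRC quotient of the geometric generic fiber. Theorem \ref{thm:etale} does not depend on it.
\end{enumerate}
\end{rem}

\section{Comparison of MRC quotients via specialization}

In this section we show that an MRC quotient with constant target specializes in a smooth proper family, and deduce Theorem \ref{thm:etale}.

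\subsection{MRC quotients and birational automorphisms}

Let $V$ be a smooth proper geometrically connected algebraic space over a field of characteristic zero. An \emph{MRC quotient} of $V$ is a dominant rational map $V\dashrightarrow Z$ such that $Z$ is not geometrically uniruled and the geometric generic fiber is irreducible and birational to a rationally connected variety. A point is not uniruled. The quotient exists, is unique up to birational equivalence, and commutes with field extensions \cite{Cam92,KMM,GHS}; see also \cite[IV.5]{Kol}.

Suppose that the field is uncountable and algebraically closed. Then the quotient restricts to a smooth proper morphism between dense open subsets, and a very general fiber contains every rational curve which meets it. These statements pass from projective varieties to algebraic spaces: by Moishezon's theorem $V$ becomes projective after blowing up smooth centers, and such blow-ups have rationally connected fibers and lift rational curves.

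We need the structure of the group of birational automorphisms of $Z$.

\begin{thm}[Hanamura \cite{Han}]\label{thm:han}
A complex variety which is not uniruled has a smooth projective model $F$ with the following property. The reduced scheme $\mathfrak B$ of birational automorphisms of $F$ is a group scheme locally of finite type, and its identity component is an abelian variety $A=\operatorname{Aut}^0(F)$.
\end{thm}

For a field $L\supset\CC$, the group $\mathfrak B(L)$ consists of the birational automorphisms of $F_L$. Each of them is therefore of the form $a\circ g$ with $a\in A(L)$ and $g\in\mathfrak B(\CC)$.

\subsection{Specialization}

The next proposition combines the deformation theory of rationally connected varieties \cite{KMM} with the argument of Matsusaka and Mumford \cite{MM}.

\begin{prop}\label{prop:spec}
Let $R\supset\CC$ be a discrete valuation ring with residue field $\kappa$. Let $V$ be a smooth proper algebraic space over $R$, with geometrically connected generic fiber $V_\eta$ and special fiber $V_0$. Let $F$ be a smooth projective complex variety and let $\psi\colon V_\eta\dashrightarrow F_\eta$ be an MRC quotient. Then the restriction $\psi_0\colon V_0\dashrightarrow F_\kappa$ is an MRC quotient.
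\end{prop}

\begin{proof}
Since $F$ is proper, $\psi$ is defined at the generic point of $V_0$, so $\psi_0$ makes sense. We may extend $R$, and so assume that it is complete and that $\kappa$ is algebraically closed. Let $n=\dim V_0$ and $k=\dim F$. Choose a smooth proper representative $V_0\supset V_0^\circ\to Z_0$ of the MRC quotient, put $k_0=\dim Z_0$, and let $G$ be a very general fiber.

Fix $x\in G(\kappa)$. By Hensel's lemma, the $R$-points of $V$ through $x$ are Zariski dense in $V_\eta$. One of them therefore lies on the closure $P\subset V_\eta$ of a general fiber of $\psi$. The closure of $P$ in $V$ is the image of a flat projective $R$-scheme with rationally connected generic fiber. Hence its special fiber is rationally chain connected \cite[IV.3.5]{Kol}. This special fiber contains $x$, so it lies in $G$. It has dimension $n-k$, and we conclude that $k\geq k_0$.

The normal bundle of $G$ in $V_0$ is trivial of rank $k_0$, and $H^1(G,\OO_G)=0$. Thus the Hilbert space of $V/R$ \cite{Art} is smooth over $R$ at $[G]$, of relative dimension $k_0$. Choose a connected open neighborhood $\mathcal H$ of $[G]$, smooth over $R$, such that:
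\begin{itemize}
\item the special fiber $\mathcal H_0$ is an open subset of $Z_0$;
\item the universal family $p\colon U\to\mathcal H$ is smooth with rationally connected fibers;
\item the evaluation map $e\colon U\to V$ is \'etale.
\end{itemize}
For the second condition, note that a very free rational curve on $G$ deforms with $G$.

Since $F$ is not uniruled, $\psi\circ e$ contracts the general fiber of $p$. So $\psi\circ e=\chi\circ p$ for a dominant rational map $\chi\colon\mathcal H_\eta\dashrightarrow F_\eta$. This gives $k\leq k_0$, hence $k=k_0$. A general member of the family $U$ then has the same dimension as the irreducible fiber of $\psi$ containing it, and so is the closure of that fiber. Distinct points of $\mathcal H$ give distinct subspaces, so $\chi$ is birational.

The divisor $\mathcal H_0$ now defines a valuation of the function field of $F\times\Spec R$ which dominates $R$. Its residue field $\kappa(Z_0)$ has transcendence degree $k$ over $\kappa$. If this were not the valuation of the special fiber $F_\kappa$, then $Z_0$ would be ruled, by the theorems of Zariski and Abhyankar \cite[VI.1.2, VI.1.3]{Kol}. Since $Z_0$ is not uniruled, $\chi$ restricts to a birational map $Z_0\dashrightarrow F_\kappa$. Finally, $\psi_0$ is the composite of this map with $V_0\dashrightarrow Z_0$.
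\end{proof}

\subsection{Proof of Theorem \ref{thm:etale}}

Let $K=\CC(B)$ and $\Gamma=\Gal(\bar K/K)$. By hypothesis there is an MRC quotient $\psi\colon X_{\bar K}\dashrightarrow F_{\bar K}$ with $F$ defined over $\CC$. We choose $F$ as in Theorem \ref{thm:han}. By uniqueness of the quotient, for each $\gamma\in\Gamma$ there is a unique $c_\gamma\in\mathfrak B(\bar K)$ with
\[
\psi=c_\gamma\circ\gamma(\psi).
\]
This is a continuous cocycle: $c_{\gamma\delta}=c_\gamma\,\gamma(c_\delta)$. Replacing $\psi$ by $a^{-1}\circ\psi$, with $a\in A(\bar K)$, replaces $c_\gamma$ by $a^{-1}c_\gamma\,\gamma(a)$.

Suppose that $\gamma$ lies in the inertia group of a place of $\bar K$ over a prime divisor of $B$. We claim that, for any choice of $\psi$,
\begin{equation}\label{eq:inertia}
c_\gamma\in A(\bar K),\quad\text{and $c_\gamma$ reduces to the identity at this place.}
\end{equation}
Let $K'/K$ be a finite Galois extension over which $\psi$ is defined, and let $R\subset K'$ be the valuation ring of the place. The element $\gamma$ acts on $X_R$ and on $F_R$, trivially on their special fibers. So $\psi$ and $\gamma(\psi)$ have the same restriction $\psi_0$ to the special fiber. Write $c_\gamma=a\circ g$ with $a\in A(K')=A(R)$ and $g\in\mathfrak B(\CC)$, and let $a_0$ be the reduction of $a$. By Proposition \ref{prop:spec}, $\psi_0$ is dominant. We may therefore restrict the identity $\psi=a\circ g\circ\gamma(\psi)$ to the special fiber and cancel $\psi_0$. This gives $a_0\circ g=\mathrm{id}$. Hence $g$ lies in the identity component of $\mathfrak B$, and \eqref{eq:inertia} follows.

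Let $\Gamma_0\subset\Gamma$ be the closed subgroup generated by all these inertia groups. By purity of the branch locus, its fixed field is the union of the function fields of the connected finite \'etale covers of $B$.

The image of $c$ in the component group of $\mathfrak B$ is a continuous homomorphism. It is trivial on $\Gamma_0$ by \eqref{eq:inertia}. So $c|_{\Gamma_0}$ defines a class in $H^1(\Gamma_0,A(\bar K))$, which is killed by some integer $m>0$. Since $A(\bar K)$ is divisible, we can change $\psi$ by an element of $A(\bar K)$ so that $c|_{\Gamma_0}$ takes values in $A[m]\subset A(\CC)$. It is then a continuous homomorphism $\Gamma_0\to A[m]$. Reduction is injective on $A(\CC)$, so \eqref{eq:inertia}, applied to the new $\psi$, shows that this homomorphism is trivial.

Thus $\psi$ is invariant under $\Gamma_0$, and is defined over $\CC(B')$ for a connected finite \'etale cover $B'\to B$. This proves the theorem at the generic point of $B'$.

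For an arbitrary point $p\in B'$, a regular system of parameters at $p$ gives a chain of specializations $p_0,p_1,\dots,p_l=p$, starting at the generic point, such that the local ring of $\overline{\{p_i\}}$ at $p_{i+1}$ is a discrete valuation ring. Apply Proposition \ref{prop:spec} to these rings in turn. \qed

\section{Proof of the main theorems}

\subsection{Positivity theorems}

Here we collect the results on which Theorem \ref{thm:variation} rests.

\begin{thm}\label{thm:kaw}
Let $h\colon\mathcal Z\to M$ be a surjective morphism with connected fibers between smooth projective complex varieties. Assume that the geometric generic fiber is not uniruled and that its birational variation equals $\dim M$. Then $\det h_*\omega_{\mathcal Z/M}^{m}$ is big for some $m>0$.
\end{thm}

This is \cite[Theorem 1.1]{Kaw} when the geometric generic fiber has a good minimal model. That hypothesis always holds. The canonical class of the fiber is pseudo-effective by \cite{BDPP}. Non-vanishing for smooth varieties \cite{OAI} gives a minimal model by \cite{Has}, and it is good by abundance \cite{OAI}.

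Next, let $S$ be a smooth projective variety and let $\Delta=\sum(1-1/m_Q)Q$ have snc support, where $m_Q\in\{1,2,\dots,\infty\}$. Let $\pi\colon S'\to S$ be a Kawamata cover adapted to $\Delta$. The orbifold cotangent bundle $\pi^*\Omega^1(S,\Delta)$ is a vector bundle on $S'$. Over a general point of $Q=\{y=0\}$, with coordinates $(y,z_2,\dots,z_d)$ on $S$, it is generated by the pull-backs of $y^{1/m_Q}\,dy/y$ and the $dz_i$.

\begin{thm}[{\cite[Theorem 7.11]{CP}}]\label{thm:cp}
If $\mathcal A$ is a big line bundle on $S$ and $\pi^*\mathcal A$ embeds in a positive tensor power of $\pi^*\Omega^1(S,\Delta)$, then $K_S+\Delta$ is big.
\end{thm}

Finally we recall some Hodge theory. From now on, all discrete valuation rings are local rings of prime divisors on normal complex varieties. A \emph{model} over such a ring $R$ is a regular integral algebraic space $Y$, proper and flat over $R$, whose special fiber has snc support. We write $\Omega^p_{Y/R}(\log)$ for the locally free sheaf of relative forms with logarithmic poles along the special fiber. It equals $\Omega^p_{Y/R}$ if $Y$ is smooth over $R$.

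Let $M$ be a smooth projective variety and $T\subset M$ an snc divisor. Consider the $k$-th cohomology of a smooth projective family over $M\setminus T$, and assume that its local monodromies are unipotent. The graded bundle $E=\bigoplus E^{p,q}$ of its canonical extension carries the Higgs field
\[
\theta\colon E^{p,q}\to E^{p-1,q+1}\otimes\Omega^1_M(\log T),\qquad\theta\wedge\theta=0.
\]
We use the following facts.
\begin{enumerate}
\item[(H1)] The canonical extension and its Hodge subbundles commute with pull-back by dominant morphisms of snc pairs \cite{Sch}.
\item[(H2)] For a projective model $Y$ over $R$, the groups $H^q(Y,\Omega^p_{Y/R}(\log))$ are the graded pieces of the Deligne extension, with residues in $[0,1)$, of the cohomology of the generic fiber \cite{Ste76,Ste77}. On a direct summand with unipotent monodromy this is the canonical extension.
\item[(H3)] Let $\mathcal K$ be the kernel of $\theta$ on some $E^{p,q}$. Then $\mathcal K^\vee$ is weakly positive \cite{Zuo,PW}. If $\mathcal K$ is locally free, this means that for every ample $\mathcal G$ and every $b>0$ there is $c>0$ such that $\Sym^{bc}\mathcal K^\vee\otimes\mathcal G^c$ is generically generated by global sections.
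\end{enumerate}

\subsection{Proof of Theorems \ref{thm:variation} and \ref{thm:main}}

The plan is to construct symmetric differentials on a parameter space $M$ for the MRC quotients. They have logarithmic poles along a divisor over which we have no control. Smoothness of $f$ will show that these poles disappear on $B$. We begin with the criterion to which the differentials will be fed; compare \cite{JK,Taj16}.

\begin{lem}\label{lem:criterion}
Let $K_0$ be a subfield of $K=\CC(B)$ which contains $\CC$, is algebraically closed in $K$, and has transcendence degree $d>0$. Let $\xi_0,\dots,\xi_l\in\Sym^q\Omega^1_{K_0/\CC}$ be non-zero and proportional, with ratios generating a field of transcendence degree $d$. Assume that each $\xi_i$ is a global section of $\Sym^q\Omega^1_{\bar B}(\log D)$. Then $\Omega^d_{\bar B}(\log D)$ contains an invertible sheaf of Iitaka dimension $d$.
\end{lem}

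\begin{proof}
We have $q>0$, because regular functions on $\bar B$ are constant. By flattening, there are a birational morphism $\nu\colon B_1\to\bar B$ from a normal projective variety and an equidimensional morphism $\varphi\colon B_1\to S$ onto a smooth projective model of $K_0$.

For a prime divisor $Q\subset S$, let $m_Q$ be the least multiplicity of a component of $\varphi^*Q$ not contained in $\nu^{-1}(D)$. Put $m_Q=\infty$ if there is no such component. By generic smoothness, $m_Q=1$ for all $Q$ meeting some dense open subset of $S$. We blow up $S$ so that the complement of this open set is an snc divisor, and replace $B_1$ by the normalized main component of the base change. Then $\Delta=\sum(1-1/m_Q)Q$ has snc support.

Near a general point of $Q=\{y=0\}$, write
\[
\xi_i=\sum_{j,J}a_{j,J}\,(dy/y)^j\,dz^J .
\]
At a general point of a component of $\varphi^*Q$ of multiplicity $m$, there are local coordinates which include the $z$'s and a function $w$ with $y=w^m$. If $m_Q<\infty$, regularity of $\xi_i$ along a component computing $m_Q$ gives $m_Q\operatorname{ord}_Q a_{j,J}\geq j$. If $m_Q=\infty$, the logarithmic condition gives $\operatorname{ord}_Qa_{j,J}\geq0$. So the $\pi^*\xi_i$ are sections of $\Sym^q\pi^*\Omega^1(S,\Delta)$. The double dual of the $\OO_S$-module generated by the $\xi_i$ is a big line bundle. By Theorem \ref{thm:cp}, $K_S+\Delta$ is big.

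Let $\mathcal N\subset\Omega^d_{\bar B}(\log D)$ be the saturated invertible subsheaf generically spanned by $\Omega^d_{K_0/\CC}$. The form $y^{1/m_Q}dy/y$ pulls back to a multiple of $w^{m/m_Q}dw/w$. This is always logarithmic, and it is regular if $m\geq m_Q$. Every prime divisor of $B_1$ dominates either $S$ or a divisor of $S$. It follows that, for divisible $\ell$, sections of $\ell(K_S+\Delta)$ pull back to sections of $\mathcal N^\ell$. Thus $\kappa(\mathcal N)\geq d$, and equality holds by the Bogomolov--Sommese vanishing theorem.
\end{proof}

Next we put Theorem \ref{thm:kaw} in a form which is insensitive to base change. The passage to a power of $Z$ is Viehweg's fiber product trick.

\begin{lem}\label{lem:form}
Let $Z$ be a smooth projective geometrically connected variety over a finitely generated extension $\LL$ of $\CC$, of transcendence degree $v>0$. Assume that $Z$ is not geometrically uniruled and has birational variation $v$. After a finite extension of $\LL$, there are integers $r,N>0$, a smooth projective variety $M$ with function field $\LL$, a big line bundle $H$ on $M$, and a non-zero element
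\[
s\in H^0(Z^r,\omega_{Z^r}^N)\otimes_{\LL}H^{-N}_{\LL}
\]
with the following property, in which $k=\dim Z^r$.

Let $\mu\colon\Spec R\to M$ be a dominant morphism, where $R$ is a discrete valuation ring. Trivialize $\mu^*H$, so that $s$ becomes a pluricanonical form $s_R$. Then for every model $Y$ over $R$ and every dominant rational map $\rho\colon Y_\eta\dashrightarrow Z^r_\eta$, the form $\rho^*s_R$ is a global section of $\Omega^k_{Y/R}(\log)^{\otimes N}$.
\end{lem}

Note that this property persists when $M$ is replaced by a smooth projective alteration and $H$ by its pull-back.

\begin{proof}
By weak semistable reduction \cite{AK}, after extending $\LL$ we may assume that $Z$ is birational to the generic fiber of a projective morphism $h\colon\mathcal Z\to M_0$ which is toroidal and flat with reduced fibers. Here $M_0$ is smooth and projective, and $\mathcal Z$ has rational Gorenstein, hence canonical, singularities. Theorem \ref{thm:kaw}, applied to a resolution of $\mathcal Z$, shows that $\det h_*\omega^m_{\mathcal Z/M_0}$ is big for some $m$. Let $r$ be the rank of this direct image.

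The $r$-fold fiber product $\mathcal Z^r$ is integral, Gorenstein and flat over $M_0$. Put $\lambda=\omega_{\mathcal Z^r/M_0}$. Away from a subset of codimension two in $M_0$, the determinant embeds in $(h_*\omega^m_{\mathcal Z/M_0})^{\otimes r}$, which is the direct image of $\lambda^m$. Fix an ample line bundle $H_0$ on $M_0$. Taking a power, and extending across codimension two, we get a non-zero section $s$ of $\lambda^N\otimes H_0^{-1}$ on $\mathcal Z^r$ for some $N$. Choose a finite cover $M\to M_0$, with $M$ smooth, on which $H_0$ becomes $H^N$.

It suffices to check that $\rho^*s_R$ is regular in codimension one. On $Y_\eta$ this holds because the generic fiber of $\mathcal Z^r$ has canonical singularities, so that $s$ is a regular pluricanonical form on $Z^r$.

Let $y$ be a generic point of the special fiber of $Y$. By properness $\rho$ extends at $y$ to a map to $\mathcal Z^r$, and $s_R$ gives a regular section of the pull-back of $\lambda^N$. Since $h$ is toroidal with reduced fibers, $\omega_{\mathcal Z/M_0}$ is contained in the determinant of the relative logarithmic cotangent bundle. Hence, \'etale locally, a generator of $\lambda$ is a combination with regular coefficients of forms $d\log g_1\wedge\dots\wedge d\log g_k$. The logarithmic differential of a non-zero rational function lies in $\Omega^1_{Y/R}(\log)$ at $y$. This proves the lemma.
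\end{proof}

Now let $f\colon X\to B$ be a smooth proper family with $v=\Var(f)>0$, and let $K=\CC(B)$. Choose a finitely generated field $\LL\subset\bar K$ of transcendence degree $v$ over $\CC$, and a smooth projective variety $Z$ over $\LL$ such that $Z_{\bar K}$ is an MRC quotient of $X_{\bar K}$. By minimality of $v$, Lemma \ref{lem:form} applies. We keep its notation. All finite extensions of $\LL$ are taken inside $\bar K$.

After another such extension, there is a generically finite surjection $W\to Z^r$, with $W$ smooth, projective and geometrically connected, on which $s$ has an $N$-th root
\[
\sigma\in H^0(W,\Omega^k_{W/\LL})\otimes H_\LL^{-1}.
\]
Replacing $M$ by an alteration, we may assume that $W$ spreads out to a smooth projective family over the complement of an snc divisor $T$, and that its $k$-th cohomology has unipotent local monodromies. Let $(E,\theta)$ be the associated Higgs bundle on $M$.

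Apply Lemma \ref{lem:form} to projective models of $W$ over the local rings of the prime divisors of $M$. It shows that $\sigma^N$, and hence $\sigma$, is logarithmic on these models. By (H2), $\sigma$ is a global section of $E^{k,0}\otimes H^{-1}$. Since $\theta\wedge\theta=0$, we obtain for every $j\geq0$ a section
\[
\theta^j\sigma\in H^0\bigl(M,\,E^{k-j,j}\otimes H^{-1}\otimes\Sym^j\Omega^1_M(\log T)\bigr).
\]
Fix the largest $j$ for which it is non-zero. Then $\theta^j\sigma$ takes values in the kernel $\mathcal K$ of $\theta$ on $E^{k-j,j}$. After blowing up $M$ and enlarging $T$, which is harmless by (H1), we may assume that $\mathcal K$ is a subbundle.

Choose a finite Galois extension $K_1/K$ which contains $\LL$ and over which the MRC quotient map to $Z$ is defined. Let $R\subset K_1$ be a discrete valuation ring lying over a prime divisor $P$ of $\bar B$. Let $\mu\colon\Spec R\to M$ be the induced morphism, and put
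\[
\Lambda_R=\Omega^1_{\bar B}(\log D)\otimes R\ \subset\ \Omega^1_{K_1/\CC}.
\]
The following lemma is the only place in this proof where smoothness of $f$ is used.

\begin{lem}\label{lem:key}
For every such $R$, the element $\mu^*(\theta^j\sigma)$ lies in
\[
\mu^*(\mathcal K\otimes H^{-1})\otimes_R\Sym^j\Lambda_R.
\]
\end{lem}

\begin{proof}
As $\mathcal K$ is a subbundle, it is enough to prove this with $E^{k-j,j}$ in place of $\mathcal K$. If $P\subset D$, then $\Lambda_R$ is the module of all logarithmic differentials of $R$. It contains the image of $\mu^*\Omega^1_M(\log T)$, and we are done.

Suppose that $P$ meets $B$, and trivialize $\mu^*H$. Let $X^r$ be the $r$-fold fiber product over $B$, and let $V=X^r\times_B\Spec R$. This is smooth and proper over $R$, and there is a dominant rational map $\rho\colon V_\eta\dashrightarrow Z^r_\eta$. Let $L\subset\Omega^k_{V/R}$ be the saturated rank one subsheaf generically spanned by the pull-backs of $k$-forms on $Z^r$. It is invertible, because it is reflexive and $V$ is regular. Write
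\[
\tau\in H^0(V,\Omega^k_{V/R}\otimes L^{-1})
\]
for the inclusion. By Lemma \ref{lem:form}, $\rho^*s_R$ is a section of $(\Omega^k_{V/R})^{\otimes N}$. Since $L$ is a subbundle in codimension one, $\rho^*s_R$ is a section of $L^N$.

By Chow's lemma and resolution of singularities, there are a projective model $Y$ over $R$ and a generically finite surjection $\phi\colon Y\to V$ such that $\rho\circ\phi$ lifts to a surjective morphism $Y_\eta\to W_\eta$. The pull-back $\sigma_Y$ of $\sigma$ is a rational section of $\phi^*L$ whose $N$-th power is regular. So it is a regular section of $\phi^*L$. Pulling back forms and multiplying by this section, we get maps
\[
\iota\colon H^q(V,\Omega^p_{V/R}\otimes L^{-1})\to H^q(Y,\Omega^p_{Y/R}(\log)),
\]
and $\iota(\tau)$ is the $k$-form $\sigma_Y$.

The cotangent sequence of the smooth morphism $X^r\to B$ pulls back to an exact sequence of vector bundles
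\[
0\to\Lambda_R\otimes_R\OO_V\to\Omega^1_{X^r}|_V\to\Omega^1_{V/R}\to0.
\]
Its $p$-th exterior power gives an extension of $\Omega^p_{V/R}$ by $\Omega^{p-1}_{V/R}\otimes\Lambda_R$. After twisting by $L^{-1}$, the connecting maps are $R$-linear maps
\[
\delta\colon H^q(V,\Omega^p_{V/R}\otimes L^{-1})\to H^{q+1}(V,\Omega^{p-1}_{V/R}\otimes L^{-1})\otimes_R\Lambda_R.
\]
The Higgs field of $Y_\eta$ is the connecting map of the analogous extension built from $\Omega^1_{Y_\eta/\CC}$ \cite[1.4.1]{Kat}. As $K_1/K$ is finite and separable, $\Omega^1_{X^r}|_{V_\eta}=\Omega^1_{V_\eta/\CC}$. Pull-back of forms and multiplication by $\sigma_Y$ are both $\OO$-linear, so over $K_1$ they give a morphism between the two extensions. Therefore $\theta\iota=\iota\delta$ over $K_1$, and
\[
\theta^j\sigma_Y=\iota(\delta^j\tau)\in H^j(Y,\Omega^{k-j}_{Y/R}(\log))\otimes_R\Lambda_R^{\otimes j}.
\]
Since $Y_\eta\to W_\eta$ is surjective, the $k$-th cohomology of $W_\eta$ is a direct summand of that of $Y_\eta$, as a polarizable variation of Hodge structure. By (H2) and (H1), the corresponding summand of $H^j(Y,\Omega^{k-j}_{Y/R}(\log))$ is $\mu^*E^{k-j,j}$. Under this inclusion $\mu^*(\theta^j\sigma)$ maps to $\theta^j\sigma_Y$, which proves the lemma.
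\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variation}]
Let $\mathcal G$ be very ample on $M$. Since $H$ is big, $H^b\otimes\mathcal G^{-2}$ has a non-zero section for some $b>0$. By (H3) there is $c>0$ such that, with $a=bc$, the bundle
\[
\Sym^a(\mathcal K^\vee\otimes H)\otimes\mathcal G^{-c}
\]
is generically generated by global sections. The power $(\theta^j\sigma)^a$ is a non-zero section of $\Sym^a(\mathcal K\otimes H^{-1})\otimes\Sym^{ja}\Omega^1_M(\log T)$. Pairing it with a general section of the bundle above gives a non-zero map
\[
\mathcal G^c\to\Sym^{ja}\Omega^1_M(\log T).
\]
For non-zero $u\in H^0(M,\mathcal G^c)$, let $\zeta_u\in\Sym^{ja}\Omega^1_{\LL/\CC}$ be its image. By Lemma \ref{lem:key}, $\zeta_u\in\Sym^{ja}\Lambda_R$ for every $R\subset K_1$ over a prime divisor of $\bar B$.

The group $G=\Gal(K_1/K)$ permutes these rings $R$. So the product in the symmetric algebra
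\[
\xi_u=\prod_{\gamma\in G}\gamma(\zeta_u)
\]
is a non-zero global section of $\Sym^q\Omega^1_{\bar B}(\log D)$, where $q=ja|G|$. Let $\LL_1\subset K_1$ be the compositum of the fields $\gamma(\LL)$. Let $K_0$ be the algebraic closure of $\LL_1^G$ in $K$, and let $d$ be its transcendence degree. Then $d\geq v$, and $\xi_u\in\Sym^q\Omega^1_{K_0/\CC}$ by Galois descent.

The $\xi_u$ are proportional. For linearly independent $u,u'$ and $x\in\CC$ we have
\[
\xi_{u+xu'}/\xi_{u'}=\prod_{\gamma\in G}\bigl(x+\gamma(u/u')\bigr).
\]
Thus the field generated by the ratios of the $\xi$'s contains the coefficients of this polynomial in $x$, and every $\gamma(u/u')$ is algebraic over it. The functions $u/u'$ generate $\LL$, so this field has transcendence degree $d$. Lemma \ref{lem:criterion}, applied to finitely many of the $\xi_u$, gives the required invertible sheaf.

If $v=\dim B$, then $d=\dim B$, so $K_{\bar B}+D$ is big.
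\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $B$ is special, Theorem \ref{thm:variation} gives $\Var(f)=0$. Take $B'$ and $F$ from Theorem \ref{thm:etale}. Given $C\to B'$, apply that theorem to the image of the generic point of $C$. We obtain a dominant rational map
\[
X\times_BC\dashrightarrow F\times C
\]
over $C$ with rationally connected general fiber. Let $\bar C$ be the smooth completion of $C$. Choose a smooth projective birational model $\tilde X$ of $X\times_BC$ which has a morphism to $F\times\bar C$, and whose part over $C$ has a morphism to $X\times_BC$.

Let $x\in\tilde X$ be a general point, with image $(z,t)\in F\times\bar C$. The preimage of $\{z\}\times\bar C$ is a smooth projective variety fibered over $\bar C$, and its fiber through $x$ is smooth and rationally connected. It has a section by \cite{GHS}, and then a section through $x$ by \cite{KMM}; see \cite[IV.6.10]{Kol}. Hence a section of $X\times_BC\to C$ passes through a general point.
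\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
Restrict $f$ to $B=\AAA^1$, $B=\GG_m$ or $B=C$, respectively. Each of these curves is special. Their connected finite \'etale covers are the identity, the maps $t\mapsto t^m$, and the isogenies. Apply the preceding proof to the identity map of $B'$. The resulting morphisms $B'\to X$ extend to the completion of $B'$, because $X$ is proper.
\end{proof}

\end{document}
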